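\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{Classification and existence of instantons on the four-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cpx}{\mathbb{C}} \newcommand{\real}{\mathbb{R}}
\newcommand{\zed}{\mathbb{Z}} \newcommand{\proj}{\mathbb{P}}
\newcommand{\oo}{{\cal O}} \newcommand{\cm}{{\cal M}}
\newcommand{\cv}{{\cal V}} \newcommand{\cd}{{\cal D}}
\newcommand{\cj}{{\cal J}} \newcommand{\cs}{{\cal S}}
\newcommand{\ad}{{\rm ad}\,} \newcommand{\Pic}{{\rm Pic}}
\newcommand{\Bun}{{\rm Bun}} \newcommand{\Spin}{{\rm Spin}}
\newcommand{\fg}{\mathfrak{g}} \newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}} \newcommand{\fu}{\mathfrak{u}}
\newcommand{\fj}{\mathfrak{j}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\maketitle

\begin{abstract}
We determine which principal bundles over a flat four-torus carry instantons,
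for every compact simple gauge group, every 't Hooft twist and every flat
metric. The only bundles of positive charge that carry none are the untwisted
$SU(n)$ and $Sp(n)$ bundles of charge one. In particular, $\Spin(n)$ for
$n\geq7$ and all the exceptional groups do have instantons of unit charge. For
all other bundles of charge at least one, we prove that the moduli space of
irreducible instantons is non-empty and connected.
\end{abstract}

\section{Introduction} \label{intro}

Anti-self-dual connections on the flat manifolds $T^d\times\real^{4-d}$ are
the minima of the Yang-Mills action with periodic boundary conditions. The
partially periodic ones have been studied in depth; see \cite{BJ,J,Mo} for
$d=2$ and \cite{CH} for $d=3$.

The fully periodic case is different. Braam and van Baal \cite{BvB} showed
that $T^4$ has no unitary instanton of charge one, whereas such instantons exist
as soon as one direction is left non-compact. Jardim \cite{J}, who classified
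the doubly-periodic $SU(2)$ instantons of unit charge, asked what mechanism
prevents them from being {\em folded} onto $T^4$.

This belongs to an older question, going back to 't Hooft's twisted solutions
\cite{tH}: in which topological sectors on $T^4$ does the action attain its
topological lower bound? For unitary groups, existence and the structure of
the moduli spaces are understood through the work of Mukai \cite{Mu1,Mu2},
Braam, Maciocia and Todorov \cite{BMT} and Yoshioka \cite{Y} on sheaves over
abelian surfaces. For a general group, instantons of large charge exist by
gluing \cite{Ta}, and flat connections are treated in \cite{BDL}. We know of no
sharp result comparable to that of Atiyah, Hitchin and Singer for $S^4$
\cite{AHS}.

In this paper we settle the existence question for all simple groups, and we
show that the moduli spaces are connected whenever the charge is at least one.
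The mechanism behind the folding obstruction turns out to be the following. An
instanton on a product of elliptic curves $E\times B$ has a {\em graph}, as in
\cite{BH,J}: a map from $B$ to the moduli space of semistable bundles over
$E$, whose degree is the charge. That moduli space is a weighted projective
space, and it is an ordinary one exactly for $SU(n)$ and $Sp(n)$. An elliptic
curve has no map of degree one to an ordinary projective space. For every other
group it has many such maps to the weighted one, and the general map is the
graph of an instanton.

Constructing bundles from such maps is the method of Friedman, Morgan and Witten
\cite{FMW} and of Donagi and Gaitsgory \cite{DG}. The main task here is the
converse, that this construction reaches every component of the moduli space.
We deduce it from the isotropy of all fibres of the graph map, an idea familiar
from Hitchin systems \cite{Gi}. Section \ref{class} states the results. Section
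\ref{hk} reduces them to one convenient metric, and section \ref{graph}
develops the graph. Sections \ref{unit}, \ref{higher} and \ref{frac} treat
unit, higher and fractional charge.

\section{Classification} \label{class}

Let $G$ be a compact, simple, simply connected Lie group of rank $r$, with
centre $Z$, coroot lattice $\Lambda$ and Weyl group $W$. Write the coroot of
the highest root as $\sum_{j=1}^r g_j\alpha_j^\vee$ and put $g_0=1$. The sum
$h=g_0+\dots+g_r$ is the dual Coxeter number. All the $g_j$ equal one precisely
when $G$ is $SU(n)$ or $Sp(n)$.

Let $X$ be an oriented flat four-torus and $P\to X$ a principal $G/Z$-bundle,
with complexified adjoint bundle $\ad P$. The bundle is determined by its
{\em twist} $w\in H^2(X;Z)$, which is the obstruction to lifting it to $G$, and
its {\em charge}
$$ k=\frac{1}{2h}\,c_2(\ad P). $$
For a given twist, the possible charges form a coset of $\zed$ in $\mathbb{Q}$.
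We call $P$ {\em exceptional} if $G$ is $SU(n)$ or $Sp(n)$, $w=0$ and $k=1$.

An {\em instanton} is an anti-self-dual connection on $P$. If one exists then
$k\geq0$, with equality only for flat connections. An instanton is
{\em irreducible} if $\ad P$ has no non-zero parallel section. Let $\cm$ be the
space of irreducible instantons modulo the group of sections of
$P\times_{G/Z}G$. For $w=0$ this is the usual moduli space of $G$-instantons,
and the moduli spaces for the other groups with the same Lie algebra are finite
quotients of the spaces $\cm$. The bundle of self-dual forms is flat and
trivial, so irreducible instantons are unobstructed. Thus $\cm$ is a
hyperk\"ahler orbifold of real dimension $4hk$, possibly empty.

\paragraph{Summary of results.}
The first two theorems hold for every flat metric on $X$.

\begin{thm} \label{exist}
A bundle of positive charge carries an instanton if and only if it is not
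exceptional.
\end{thm}

\begin{thm} \label{conn}
If $k\geq1$ and $P$ is not exceptional, then $\cm$ is non-empty and connected.
Almost every instanton in $\cm$ has holonomy dense in $G/Z$.
\end{thm}

In holomorphic terms, the stable principal bundles of such a topological type
form a non-empty irreducible moduli space, on every complex two-torus and for
every K\"ahler class. For $0<k<1$ we prove existence only.

The last result describes $\cm$ for the {\em adapted} product metrics on
$X=E\times B$ defined in section \ref{graph}.

\begin{thm} \label{fibr}
Let $k\geq1$, let $P$ be non-exceptional, and give $X$ an adapted metric. There
is an open holomorphic map $\Pi:\cm\to\cs$ with isotropic fibres, where $\cs$
is a bundle of weighted projective spaces over an elliptic curve and
$\dim_\cpx\cs=hk$. Over a dense Zariski open subset of $\cs$, the fibres are
torsors under abelian varieties.
\end{thm}

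\section{The Hitchin-Kobayashi correspondence and the choice of metric}
\label{hk}

Choose a complex structure on $X$ compatible with the metric, and let $\omega$
be the K\"ahler class. Let $P$ also denote a holomorphic structure on the
complexified bundle. A reduction of $P$ to a proper parabolic subgroup, defined
outside a finite set, gives a saturated subsheaf of nilradicals
$\fu\subset\ad P$. We say that $P$ is {\em stable} if
$c_1(\fu)\cdot\omega<0$ for all such reductions, and {\em semistable} if
$c_1(\fu)\cdot\omega\leq0$ for all of them.

We use the Hitchin-Kobayashi correspondence in the following form
\cite{AB,LT,RS}. The bundle $P$ is semistable if and only if $\ad P$ is. It is
stable if and only if $\ad P$ is a sum of stable bundles of degree zero and has
no non-zero holomorphic section. The space $\cm$ is homeomorphic to the moduli
space of stable holomorphic structures. Finally, a stable bundle with reductive
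structure group, all of whose characters have degree zero, carries an
anti-self-dual connection.

\paragraph{Walls.}
By the Bogomolov inequality and the Hodge index theorem \cite[\S4.C]{HL}, there
is an integer $N=N(G,k)>0$ with the following property. Let $F$ be a semistable
bundle of rank at most $\dim G$, with $c_1=0$ and $c_2\leq2hk$. If $\xi$ is the
first Chern class of a saturated subsheaf of degree zero, then either $\xi=0$ or
$-N\leq\xi^2<0$. We call any $\xi\in H^2(X;\zed)$ with $-N\leq\xi^2<0$ a
{\em wall class}. A K\"ahler class {\em lies on a wall} if it is orthogonal to
a wall class of type $(1,1)$.

\begin{lem} \label{walls}
Let $\omega_t$, $0\leq t\leq1$, be a segment of K\"ahler classes whose interior
meets no wall, and let $P$ be $\omega_0$-stabl e. Then $P$ is
$\omega_1$-semistable. It is $\omega_1$-stable unless $\omega_1$ lies on a wall.
\end{lem}
\begin{proof}
The holonomy group of the corresponding instanton fixes no vector in $\fg$, so
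its characters have finite image. Hence each stable summand $F$ of $\ad P$ has
$c_1=0$ and $0\leq c_2\leq2hk$. The largest $\omega_t$-degree of a non-zero
subsheaf of $F$ of smaller rank is a convex, continuous function of $t$, negative
at $t=0$. At its first zero, $F$ is semistable and has a saturated subsheaf of
degree zero with $c_1\neq0$. So that zero lies on a wall.
\end{proof}

Flat metrics on $X$, up to scale, correspond to positive definite three-planes
in $H^2(X;\real)$, namely their spaces of self-dual classes. The compatible
complex structures correspond to the oriented two-planes inside the three-plane.
Call a metric {\em generic} if no wall class is anti-self-dual. The other metrics
form a locally finite union of submanifolds of codimension three, so the generic
metrics form a connected open set.

The next proof is the usual twistor path argument; compare \cite{PT}.

\begin{prop} \label{generic}
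The spaces $\cm$ for any two generic metrics are homeomorphic.
\end{prop}
\begin{proof}
It is enough to compare two nearby generic three-planes. Choose nearby bases
$(a,b,c)$ and $(a',b',c')$ of them, no member of which is orthogonal to a wall
class. Consider the positive three-planes spanned by
$$ (a,b,c),\quad (a',b,c),\quad (a',b',c),\quad (a',b',c'). $$
Consecutive ones share a two-plane, and so a complex structure, for which no wall
class has type $(1,1)$. By lemma \ref{walls}, the two metrics have the same
stable bundles.
\end{proof}

\paragraph{The two-form.}
Let $X'$ be a smooth projective surface, $Y$ a smooth affine variety and $F$ a
coherent sheaf on $X'\times Y$. Let $\tau(F)$ be the component of
${\rm ch}_2(F)\in H^2(X'\times Y,\Omega^2)$ in
$H^2(X',\oo)\otimes H^0(Y,\Omega^2)$. This is the two-form of Mukai and Tyurin;
see \cite[Ch.~10]{HL} and \cite{OG}. It has the following properties.
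\begin{itemize}
\item It is additive in exact sequences and compatible with pull-back.
\item If $F$ is locally free with Kodaira-Spencer map $\kappa$, then $\tau(F)$
is a fixed non-zero multiple of $(u,v)\mapsto{\rm tr}(\kappa(u)\kappa(v))$.
\item If $F$ is supported on the graphs of maps $z_i:Y\to X'$, with
multiplicities $m_i$, then the pairing of $\tau(F)$ with a holomorphic two-form
$\eta$ is $\sum m_iz_i^*\eta$.
\end{itemize}
In particular, if $X$ is algebraic and $Y$ carries a family of stable bundles
with bijective Kodaira-Spencer map, then $\tau(\ad P)$ is the holomorphic
symplectic form. It is non-degenerate by Serre duality.

\begin{prop} \label{special}
Let $k\geq1$. If $\cm$ is non-empty and connected for generic metrics, then it
is so for every flat metric.
\end{prop}
\begin{proof}
Fix a metric and an integral class of positive square. Choose the compatible
complex structure in which this class has type $(1,1)$, so that $X$ is an abelian
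surface. Choose a K\"ahler class $\omega'$ near $\omega$ such that the segment
$(\omega,\omega']$ meets no wall. The flat metric in the class $\omega'$ is
generic. By lemma \ref{walls}, the $\omega$-stable bundles are
$\omega'$-stable, so they form a Zariski open subset of a connected orbifold.
We only have to show that this subset is non-empty.

Suppose it is empty. Take a family of $\omega'$-stable bundles, over a smooth
affine variety $Y$ of dimension $2hk$, with bijective Kodaira-Spencer map. Each
member is $\omega$-semistable but not $\omega$-stable. So it has a reduction,
outside a finite set, to a proper parabolic subgroup all of whose characters
have $\omega$-degree zero. For a minimal such parabolic, the associated bundle
for the Levi factor $K$ is $\omega$-stable, and it extends to a bundle $P_K$ on
$X$ \cite{CS}. These reductions form a bounded family. Hence, after replacing
$Y$ by an \'etale cover of an open subset, they and the bundles $P_K$ fit into
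families over $Y$.

Let $P_0$ be the bundle induced from $P_K$, with charge $k_0$. The reduction
filters $\ad P$ by saturated subsheaves, and $\ad P_0$ is the double dual of the
graded sheaf. Let $z_1,\dots,z_p$ be the points where the graded sheaf is not
locally free, and $m_i$ its colength at $z_i$. We may assume that the $z_i$ are
maps $Y\to X$. A smooth splitting of the reduction identifies $P$ with $P_0$ on a
small sphere around $z_i$, and $m_i$ is the resulting relative second Chern
number of the adjoint bundles. So $m_i$ is a positive multiple of $2h$, and
$p\leq\ell:=k-k_0$.

Let $s\geq1$ be the dimension of the centre of $K$. Let $h_i$ be the dual Coxeter
numbers of its simple factors and $k_i\geq0$ the charges of $P_K$ in these
factors. By Riemann-Roch, $h^1(\ad P_K)=2s+2\sum h_ik_i$. Now $\tau(\ad P)$ is
the sum of $\tau(\ad P_0)$ and of forms pulled back by the maps $z_i$. Therefore
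\begin{equation} \label{rank}
hk=\tfrac12\,{\rm rank}\,\tau(\ad P)\ \leq\ s+\sum h_ik_i+\ell .
\end{equation}

We claim that $h_i\leq h-s$. Let $r_i\leq r-s$ be the rank of the factor. If it
has only short roots of $G$, it is of type $A$, and $h_i=r_i+1\leq h-s$ because
$h\geq r+1$. Otherwise its highest root is long in $G$. The coefficients of the
corresponding coroot are then at most the $g_j$, whence
$h-h_i\geq r-r_i\geq s$. This proves the claim. Note also that $1\leq h-s$.

The bundle $P_K$ carries an anti-self-dual connection. The central part of its
curvature is non-zero, since $c_1(\fu)\cdot\omega'<0$. The Chern-Weil formula
thus gives $k_0>\sum k_i$. So the right-hand side of (\ref{rank}) is strictly
less than $s+(h-s)k$, which is at most $hk$ as $k\geq1$. This is a
contradiction.
\end{proof}

\section{The graph of an instanton} \label{graph}

\paragraph{Adapted metrics.}
We can write $X=E\times B$ as a product of two-tori so that $w$ restricts to zero
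on $E$. If $Z$ is cyclic, lift $w$ to an integral alternating form and put it in
the normal form $a\,e^1\wedge e^3+a'\,e^2\wedge e^4$, with $E$ spanned by
$e_1,e_2$. In this case we always use such a decomposition, so that $w$ lies
entirely in the mixed part $H^1(E)\otimes H^1(B)$. If $Z=(\zed/2)^2$, then $w$
is a pair of alternating forms on $(\zed/2)^4$. Any non-zero vector lies in a
plane isotropic for both, and this plane lifts to a direct summand of $\zed^4$.

Give $E$ and $B$ non-isogenous complex structures. The N\'eron-Severi group is
then generated by the class $f$ of $E$ and the class $\sigma$ of $B$. The product
metric in the class $f+t\sigma$ is called {\em adapted} if $0<t<1/N$. A wall
class $a\sigma+bf$ has $1\leq|a|,|b|\leq N$, so none of these classes lies on a
wall. Hence adapted metrics are generic and all have the same stable bundles.
Letting $t\to0$, we see that a stable bundle is semistable on the general fibre
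of $X\to B$.

\paragraph{Bundles over an elliptic curve.}
Let $\Bun$ be the stack of $G^\cpx$-bundles on $E$, and put
$A=\Pic^0(E)\otimes\Lambda$. Let $T\subset G^\cpx$ be the maximal torus, with Lie
algebra $\ft$. We need two known facts. The first is Looijenga's theorem in the
form given by \cite{Lo,BS,La,FM,Da}. The second is the local structure of the
semistable locus \cite{LN,FGL}.

\smallskip
\noindent{\bf (I)} The Picard group of $\Bun$ is freely generated by a line
bundle $\Theta$ with $\Theta^{2h}=\det R\Gamma(E,\ad)^{-1}$. The ring
$R=\bigoplus_n H^0(\Bun,\Theta^n)$ is a polynomial ring on generators of degrees
$g_0,\dots,g_r$, whose common zeros are the unstable bundles. On $A$, the bundle
$\Theta$ is ample and $W$-linearized, with trivial action on the fibre over $0$.
Moreover $R=\bigoplus_nH^0(A,\Theta^n)^W$, and ${\rm Proj}\,R=A/W$ is the moduli
space of semistable bundles.

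\smallskip
\noindent{\bf (II)} Represent $x\in A$ by a flat unitary connection, and let
$H_x\subset G^\cpx$ be the centralizer of its holonomy. This reductive group
contains $T$. Its roots are those with $\alpha(x)=0$, and $N_{H_x}(T)/T$ is the
stabilizer $W_x$. The map $\phi\mapsto\bar\partial_x+\phi\,d\bar z$ identifies
the part of the stack $[\fh_x/H_x]$ over a small neighbourhood of $0$ in
$\ft/W_x$ with the semistable part of $\Bun$ over a neighbourhood of $[x]$ in
$A/W$.

\smallskip
Put $V={\rm Spec}\,R\cong\cpx^{r+1}$. Let $\widetilde V$ be the complement of
the zero section in $\Theta^{-1}\to A$, so that $\widetilde V/W=V\setminus0$.
The reflection $s_\alpha$ fixes $x$ if and only if $\alpha(x)=0$, because
coroots are primitive in $\Lambda$. In that case it acts trivially on
$\Theta_x$, since it is induced by a copy of $SL_2$ in $H_x$.

The {\em discriminant} $D\subset V$ is the cone over the image of the divisors
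$\{\alpha(x)=0\}$. By purity of the branch locus, $\widetilde V\to V\setminus0$
is unramified outside $D$. Let $D^\circ\subset D\setminus0$ be the smooth open
part lying over points with $W_x=\{1,s_\alpha\}$. Then $D\setminus D^\circ$ has
codimension at least two in $V$.

\paragraph{Definition of the graph.}
Fix a $Z$-gerbe on $X$ with class $w$, and regard $P$ as a $G^\cpx$-bundle
twisted by it. Since $G$ is 2-connected, the points of $\cm$ are exactly the
isomorphism classes of stable twisted bundles of charge $k$. The gerbe is trivial
over $E\times U$ for every disc $U\subset B$. A change of trivialization tensors
our bundles by an element of $\Gamma=H^1(E;Z)$, and the resulting monodromy
$m:\pi_1(B)\to\Gamma$ is the mixed part of $w$.

The finite group $\Gamma$ acts on $\Bun$ and preserves $\Theta$. Hence a central
extension $\widehat\Gamma$ of $\Gamma$ by $\cpx^*$ acts on $V$, and also on
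$\widetilde V$, where it commutes with $W$. We choose the generators of $R$ so
that the action on $V$ is linear.

Let $L$ be a holomorphic principal $\widehat\Gamma$-bundle on $B$ lifting $m$.
Such lifts exist and form a torsor under $\Pic(B)$. On the finite covering of $B$
defined by $m$, the lift $L$ becomes a line bundle; we define $\deg L$ as its
degree divided by the degree of the covering. Put
$$ \cv=L\times_{\widehat\Gamma}V=\bigoplus_g\cv_g,\qquad
   \cd=L\times_{\widehat\Gamma}D, $$
where $\cv_g$ is the summand of weight $g$. Each $\cv_g$ is polystable of slope
$g\deg L$. So if $\deg L>0$, then $h^0(\cv)=h\deg L$.

Evaluating $\Theta$ and the generators of $R$ on the restrictions of $P$ to the
fibres gives a lift $L$ and a section $\gamma$ of $\cv$. We call this pair, up
to isomorphism, the {\em graph} of $P$. By (I) and Riemann-Roch, $\deg L=k$, and
$\gamma$ vanishes exactly at the unstable fibres. The pairs with $\deg L=k>0$ and
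$\gamma\neq0$ form a bundle $\cs$ of weighted projective spaces of dimension
$hk-1$ over a torsor under $\Pic^0(B)$. We obtain a holomorphic map
$$ \Pi:\cm\to\cs,\qquad \dim_\cpx\cm=2hk,\qquad\dim_\cpx\cs=hk. $$

\begin{lem} \label{iso}
The fibres of $\Pi$ are isotropic. In particular they have dimension at most
$hk$.
\end{lem}
\begin{proof}
The graph of $P$ determines the {\em spectral curve}
$$ \{(\lambda,b)\in\Pic^0(E)\times B\ :\
   H^0(E\times b,\ad P\otimes\lambda^{-1})\neq0\}. $$
Its vertical components lie over the set $\Sigma\subset B$ of unstable fibres.
In an algebraic versal family, the members with a given spectral curve form a
constructible set. So it suffices to show that $\tau(\ad P)=0$ for a family with
constant spectral curve over a smooth irreducible affine variety $Y$. We may
shrink $Y$ and pass to \'etale covers.

Choose a finite map $B'\to B$ from a smooth curve over which the horizontal part
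of the spectral curve splits into sections. Let $F$ be the pull-back of $\ad P$
to $E\times B'\times Y$. Over the generic point of $B'\times Y$, it has a
filtration whose quotients are line bundles of degree zero given by these
sections. Extend this to a filtration of $F$ by saturated subsheaves. After
shrinking $Y$, the quotients are flat families of torsion-free sheaves, of the
form
$$ I_{Z_i}\otimes N_i\otimes M_i . $$
Here $N_i$ is pulled back from $E\times B'$, the line bundle $M_i$ is pulled back
from $B'\times Y$, and $Z_i$ is finite over $Y$.

On a semistable fibre, a non-zero map from a line bundle of degree zero to $F$
vanishes nowhere, and its cokernel is again a semistable bundle of degree zero.
By induction along the filtration, each $Z_i$ lies over $\Sigma$. So the points
of $Z_i$ move on a fixed curve and contribute nothing to $\tau$. Also
$\tau(N_i\otimes M_i)=0$, since the component of $c_1(N_i\otimes M_i)$ in
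$H^1(\oo)\otimes\Omega^1_Y$ comes from $H^1(B',\oo)$, and $H^2(B',\oo)=0$. Thus
$\tau(F)=0$. Finally, $H^2(X,\oo)$ injects into $H^2(E\times B',\oo)$.
\end{proof}

\paragraph{Recovering a bundle from its graph.}
Let $\deg L>0$. A section $\gamma$ of $\cv$ is {\em simple} if it meets $\cd$
only in $L\times_{\widehat\Gamma}D^\circ$, and does so transversally. Its
{\em cameral cover} $\varpi:\widetilde B\to B$ is the pull-back by $\gamma$ of
the $W$-cover $L\times_{\widehat\Gamma}\widetilde V\to\cv\setminus0$. It is a
smooth curve.

Each irreducible component of $\cd$ is cut out by a homogeneous polynomial of
positive degree, with values in a line bundle of positive degree. Hence
\begin{equation} \label{meets}
\mbox{every section of $\cv$ meets every irreducible component of $\cd$.}
\end{equation}
In particular, for a simple graph every root is conjugate to the root at some
branch point. Also $W_x$ is trivial at the general point of the graph, since this
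holds near a branch point.

The following lemma is a case of the abelianization of \cite{DG}; the count of
components is modelled on the one for Hitchin fibres \cite{DP}.

\begin{lem} \label{fibre}
Let $\gamma$ be simple, with connected cameral cover. The twisted bundles with
graph $\gamma$ form a non-empty torsor under an abelian variety, and they are all
stable.
\end{lem}
\begin{proof}
We first work over a small disc $U$ centred at $b\in B$, using (II).

If $\gamma(b)\notin\cd$, then $\fh_x=\ft$, and a bundle on $E\times U$ is given
by a map $U\to\ft$. The graph lifts to such a map because $\varpi$ is unramified
at $b$. The lift is unique up to $W_x$, and the automorphisms of the bundle are
the maps $U\to T$.

If $\gamma(b)\in\cd$, then $H_x$ is connected with derived group $SL_2$. A bundle
is given by a map $\phi_0+\phi_1$ from $U$ to $\fh_x$, with $\phi_0$ central and
$\phi_1\in\mathfrak{sl}_2$. The graph prescribes $\phi_0$ and $\det\phi_1$, and
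the latter has a simple zero at $b$. Such a $\phi_1$ exists. It has a cyclic
vector, so it is conjugate under $SL_2(\oo_U)$ to the companion matrix. The
automorphisms are the maps $U\to H_x$ commuting with $\phi_1$; they commute with
each other and include $\alpha^\vee(-1)$.

So bundles with graph $\gamma$ exist locally on $B$, are locally isomorphic, and
have a well-defined sheaf $\cj$ of commutative automorphism groups. The
obstruction to global existence lies in $H^2(B,\cj)$, and the isomorphism classes
form a torsor under $H^1(B,\cj)$. The local descriptions give an exponential
sequence
$$ 0\to\underline\Lambda\to\fj\to\cj\to{\cal C}\to0, $$
where $\underline\Lambda=(\varpi_*\Lambda)^W$ and
$\fj=(\varpi_*\oo\otimes\ft)^W$, and $\cal C$ is a sheaf of finite groups
supported at the branch points. The groups $H^2(\fj)$, $H^3(\underline\Lambda)$
and $H^2({\cal C})$ vanish. Hence $H^2(\cj)=0$ and global bundles exist.

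The same sequence identifies the cokernel of $H^1(\fj)\to H^1(\cj)$ with
$H^2(\underline\Lambda)/H^0({\cal C})$. By Poincar\'e duality,
$H^2(\underline\Lambda)$ is the group of $W$-coinvariants of $\Lambda$. At a
branch point with root $\alpha$, consider the local section
$\alpha^\vee(-1)=\exp(\pi i\alpha^\vee)$ of $\cj$. Its logarithm changes sign
around that point, so the connecting map sends it to $\pm\alpha^\vee$. All roots
occur up to conjugacy, and the coroots generate $\Lambda$. So the cokernel is
zero. Therefore $H^1(\cj)$ is a quotient of
$H^1(\fj)=(H^1(\widetilde B,\oo)\otimes\ft)^W$ by a lattice commensurable with
$(H^1(\widetilde B,\zed)\otimes\Lambda)^W$. It is an abelian variety, isogenous
to one contained in ${\rm Jac}(\widetilde B)\otimes\Lambda$.

It remains to prove stability. Take a parabolic reduction of such a bundle $P$,
with subsheaves $\fu\subset\mathfrak p\subset\ad P$. The fibres are semistable,
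so $c_1(\fu)\cdot f\leq0$. Suppose that equality holds. On a general fibre,
$\ad P$ is a sum of line bundles of degree zero and its space of sections is the
Cartan subalgebra $\ft$. There $\fu$ is a direct summand, and it has no sections
because they would be nilpotent. So $\fu^*=\ad P/\mathfrak p$ has no sections
either, and $\ft\subset\mathfrak p$. The sum of the roots occurring in $\fu$ is
then a non-zero weight invariant under the monodromy of $\varpi$. This is absurd,
as the monodromy group is $W$.

Thus $c_1(\fu)\cdot f\leq-1$ for every reduction. The numbers
$c_1(\fu)\cdot\sigma$ are bounded above, so $P$ is stable for $f+t\sigma$ with
$t$ small, and hence for every adapted metric.
\end{proof}

\section{Instantons with unit charge} \label{unit}

A semistable bundle of slope greater than one on an elliptic curve is globally
generated. So $\cv$ is globally generated if $\deg L>1$. If $\deg L=1$, the same
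holds for $\cv_g$ with $g\geq2$, while $\cv_1$ is a sum of line bundles of degree
one. Evaluation of sections then fails to be surjective at finitely many points
of $B$, which we call {\em base points}.

For the exceptional bundles $\cv$ is a sum of copies of one line bundle, and every
section vanishes at its base point. So every holomorphic structure has an
unstable fibre. The next lemma shows that the other bundles behave quite
differently.

\begin{lem} \label{base}
Let $\deg L=1$. Suppose that $G$ is not $SU(n)$ or $Sp(n)$, or that $w\neq0$.
Then at each base point the general section of $\cv$ lies outside $\cd$.
\end{lem}
\begin{proof}
There are three cases.

\smallskip
\noindent{\it Case I: $G$ is not $SU(n)$ or $Sp(n)$.}
The image of evaluation contains all the summands of weight at least two. So it
is enough to find $x\in A$ at which no root vanishes, and at which every element
of $H^0(A,\Theta)^W$ vanishes.

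The Dynkin diagram contains a subdiagram of type $G_2$, $B_3$ or $D_4$. Let
$\Phi$ be its root system, and let $\iota\in W$ be the element of its Weyl group
acting as $-1$ on $\Phi$. Choose a subsystem of type $A_2$ consisting of long
roots of $\Phi$. In the corresponding subvariety $A_2\subset A$, let $x_0$ be the
$SL_3$-bundle which is the sum of the three line bundles of order two. Each root
of $\Phi$ restricts to a root of $SL_3$, or to a weight of the standard
representation or its dual. So none of them vanishes at $x_0$.

Let $A'$ be the identity component of the fixed locus of $\iota$ in $A$. The
roots in $\Phi$ vanish on $A'$, and the other roots are non-constant on it. Hence
no root vanishes at a general point $x$ of $x_0+A'$.

The element $\iota$ fixes $x_0+A'$ pointwise, so it acts on the fibres of
$\Theta$ there by a constant sign. We compute it at $x_0$. The subgroup $SL_3$
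has Dynkin index one, so $\Theta|_{A_2}$ is the pull-back of $\oo(1)$ from the
plane of divisors of the functions $a_0+a_1\wp+a_2\wp'$. On this plane $\iota$
changes the sign of $a_2$. The origin of $A_2$ maps to $(1:0:0)$, where $\iota$
acts trivially on the fibre, and $x_0$ maps to $(0:0:1)$. So the sign is $-1$,
and every invariant section of $\Theta$ vanishes at $x$.

\smallskip
In the remaining cases $\cv=\cv_1$, and $m\neq0$ by our choice of decomposition.
Since $\cv$ is a sum of line bundles of equal degree, the image $\Gamma_0$ of $m$
is diagonalizable on $\proj(V)$. It acts non-trivially, since it moves the
trivial bundle, so there are at least two eigenspaces. Distinct eigenspaces give
non-isomorphic line bundles, with distinct base points. Hence the image of
evaluation always contains an eigenspace, and it suffices to show that no
eigenspace lies in $D$.

\smallskip
\noindent{\it Case II: $G=SU(n)$.}
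Here $\proj(V)$ is a complete linear system of degree $n$ on $E$, the group
$\Gamma_0$ acts by translations, and $D$ corresponds to the non-reduced divisors.
An eigenspace is the pull-back of a complete linear system on the elliptic curve
$E/\Gamma_0$. Its general member is reduced.

\smallskip
\noindent{\it Case III: $G=Sp(n)$.}
Here $\proj(V)$ is the space of divisors of degree $n$ on $\proj^1=E/\pm1$, and
$D$ corresponds to those that are non-reduced or contain one of the four branch
points. The group $\Gamma_0\subset E[2]$ permutes the branch points freely, and
its non-trivial stabilizers on $\proj^1$ have order two. A member of an eigenspace
is therefore the sum of a fixed reduced divisor, supported on points with
non-trivial stabilizer, and the pull-back of a member of a complete linear system
on $\proj^1/\Gamma_0$. The general one lies outside $D$.
\end{proof}

The bundles left out of this lemma carry no instantons, by the argument of
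\cite{BvB}, which we recall. The inclusion $Sp(n)\subset SU(2n)$ preserves the
charge, so it suffices to treat $SU(n)$. Splitting off flat summands leaves a
unitary instanton of some rank $n'\geq1$ with $c_1=0$, $c_2=1$ and no flat
factor. Its Nahm transform is a line bundle with $c_1=0$ and ${\rm ch}_2=-n'$,
which is impossible.

One instanton of unit charge for $G_2$ can be seen directly. The subgroup
$SO(4)\subset G_2$ is a quotient of a long and a short root $SU(2)$. Give both
factors the twist $e^1\wedge e^2$. The first then has instantons of charge one
\cite{BMT}, the second has a flat connection, and together they define an
untwisted $G_2$-instanton of charge one.

\section{Instantons of higher charge} \label{higher}

From here on, unit charge and higher charge can be treated together.

\begin{lem} \label{bertini}
Suppose that $\deg L>1$, or that the hypotheses of lemma \ref{base} hold. Then
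the general section of $\cv$ is simple and has connected cameral cover.
\end{lem}
\begin{proof}
Put $S=H^0(B,\cv)$ and let $B^\circ$ be the complement of the base points.
Evaluation $S\times B^\circ\to\cv|_{B^\circ}$ is a bundle of affine spaces. So
over $B^\circ$ the general section avoids any given subvariety of codimension
two, and it is transversal to $\cd$ by Sard's theorem. At the base points it
avoids $\cd$ by lemma \ref{base}. Hence it is simple.

Next we show that the sections contained in $\cd$ have codimension at least two
in $S$. Otherwise, all sections in some irreducible hypersurface $S'\subset S$ lie
in one irreducible component $\cd'$ of $\cd$. The preimage of $\cd'$ in
$S\times B^\circ$ is an irreducible hypersurface containing $S'\times B^\circ$,
so the two coincide. The general section then misses $\cd'$ over $B^\circ$, and
also at the base points. This contradicts (\ref{meets}).

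Let ${\cal U}\subset S\times B^\circ$ be the complement of the preimage of $\cd$.
The cameral covers form an unramified $W$-cover of $\cal U$. It is connected,
being a bundle of affine spaces over an open subset of the connected manifold
$L\times_{\widehat\Gamma}\widetilde V$. The projection ${\cal U}\to S$ is smooth
with connected fibres, and it is onto outside codimension two. As $S$ is simply
connected, Nori's lemma \cite[Lemma 1.5]{No} shows that the fundamental group of
the general fibre maps onto $\pi_1({\cal U})$. So the general cameral cover is
connected.
\end{proof}

\paragraph{Proof of theorem \ref{fibr}.}
The degrees of the lifts $L$ form a coset of $\zed$. By lemmas \ref{bertini} and
\ref{fibre}, each such degree greater than one is the charge of a bundle with
twist $w$. So this is the coset of charges, and $\cs$ is non-empty.

By lemma \ref{bertini}, there is a dense Zariski open set $\cs^\circ\subset\cs$
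of simple graphs with connected cameral cover. By lemma \ref{fibre}, the fibres of
$\Pi$ over $\cs^\circ$ are non-empty torsors under abelian varieties. By lemma
\ref{iso}, all fibres are isotropic and have dimension at most
$hk=\dim\cm-\dim\cs$. Since $\cs$ is normal, Remmert's open mapping theorem shows
that $\Pi$ is open. \qed

\paragraph{Proof of theorem \ref{conn}.}
First take an adapted metric. The map $\Pi^{-1}(\cs^\circ)\to\cs^\circ$ is open
and surjective, with connected fibres and connected base. So
$\Pi^{-1}(\cs^\circ)$ is non-empty and connected. It is dense in $\cm$ because
$\Pi$ is open. Thus $\cm$ is non-empty and connected. Propositions \ref{generic}
and \ref{special} extend this to every flat metric.

Now suppose that an instanton in $\cm$ reduces to a proper closed subgroup $H$,
and write $\fg=\fh\oplus\fh^\perp$. The kernel of the action of $\fh$ on
$\fh^\perp$ is a proper ideal of $\fg$, hence zero. So the bundle associated to
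$\fh^\perp$ is not flat. It therefore has $c_2>0$, and by the index theorem it has
non-zero first cohomology. The $H$-instantons thus form a subset of $\cm$ of
smaller dimension. There are only countably many conjugacy classes of closed
subgroups, and countably many bundles for each. So the union of these subsets has
measure zero. \qed

\section{Instantons of fractional charge} \label{frac}

To finish, we treat $0<k<1$ by reducing to unitary subgroups.

\begin{lem} \label{typeA}
If $G=SU(n)$ and $0<k<1$, then $P$ carries an instanton for every flat metric.
\end{lem}
\begin{proof}
Lift $P$ to a $U(n)$-bundle with $c_1^2>0$, which is possible after tensoring
with a line bundle. Choose the compatible complex structure in which $c_1$ has
type $(1,1)$, so that $X$ is an abelian surface. The Mukai vector has square
$2nk>0$. By \cite[Theorem 0.1]{Y}, and taking direct sums if the vector is not
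primitive, semistable sheaves with these invariants exist for every general
polarization. Take one whose direction is close to the projection of $\omega$ to
the real N\'eron-Severi space. We get a sheaf that is slope semistable for
$\omega$.

The double dual of its Jordan-H\"older graded sheaf is a polystable bundle with
the same $c_1$, and with charge $k-\ell\geq0$ for some integer $\ell\geq0$. So
$\ell=0$, and its Hermitian-Einstein connection induces an instanton on $P$.
\end{proof}

We also need flat connections. For a prime $p$, a class in $H^2(X;\zed/p)$ is
{\em decomposable} if it is a product of two classes of degree one. Every class
is a sum of two decomposable ones. A decomposable twist for $SU(p)$ is carried by
a flat connection, built from the clock and shift matrices. For $p=2$ and $p=3$
every other twist has non-integral charge. Together with lemma \ref{typeA}, this
shows that every twist for $SU(2)$ or $SU(3)$ is carried by an instanton of charge
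in $[0,1)$. The same holds for $SU(4)=\Spin(6)$: a twist of integral charge has
the normal form $a\,e^1\wedge e^3+a'\,e^2\wedge e^4$ with $aa'\equiv0$ modulo $4$,
and is carried by a flat connection built from one clock and shift pair of size
four, or two of size two.

\paragraph{Proof of theorem \ref{exist}.}
The exceptional bundles were excluded in section \ref{unit}, and theorem
\ref{conn} covers all other bundles with $k\geq1$. Let $0<k<1$. It suffices to
find an instanton with twist $w$ and charge in $[0,1)$, since that charge must
equal $k$. In each case below we combine connections for commuting subgroups, all
of which are flat except for those of Dynkin index one. The charges then add.
Whenever $w$ has coefficients in $\zed/2$ or $\zed/3$, we write $w=w'+w''$ with
both terms decomposable.

\smallskip
\noindent{\it $SU(n)$.} This is lemma \ref{typeA}.

\smallskip
\noindent{\it $G_2$, $F_4$, $E_8$.} The centre is trivial, so all charges are
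integers.

\smallskip
\noindent{\it $\Spin(2n+1)$, $n\geq3$.} The sum of flat $SO(3)$-bundles with
twists $w'$ and $w''$ is a flat $SO(6)$-bundle with $w_2=w$. So again all charges
are integers.

\smallskip
\noindent{\it $Sp(n)$.} Both $Sp(1)$ and $O(2)$ contain anticommuting pairs. Use
them to carry $w'$ and $w''$ respectively. The tensor product is a flat connection
for $Sp(2)$ with twist $w$. Now use the subgroup $Sp(2)^j$ or
$Sp(1)\times Sp(2)^j$, with twist $w$ in every factor. Take the $Sp(2)$ factors
flat, and the $Sp(1)$ factor of charge less than one.

\smallskip
\noindent{\it $\Spin(2n)$, $n\geq4$.} Use $\Spin(2n_0)\times\Spin(4)^j$, where
$n_0\in\{2,3\}$. Let $v\in H^2(X;\zed/2)$ be the image of $w$ under the central
character of the vector representation. Write $v=v'+v''$ with decomposable terms,
and give each of the last $j$ factors $\Spin(4)=SU(2)\times SU(2)$ a flat
connection with twist $(v',v'')$. There is a unique twist for $\Spin(2n_0)$ making
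the total twist equal to $w$. If $n_0=3$, carry it by an instanton of charge less
than one. If $n_0=2$, use charges in $\{0,\frac12\}$ for the two $SU(2)$ factors.
Their sum is congruent to $k$ modulo $\zed$, so it is $\frac12$.

\smallskip
\noindent{\it $E_6$.} Use $SU(3)^3$, under which
${\bf27}=({\bf3},\bar{\bf3},{\bf1})\oplus({\bf1},{\bf3},\bar{\bf3})
\oplus(\bar{\bf3},{\bf1},{\bf3})$. The twists $(w+w',\,w',\,-w'')$ give total
twist $w$. Take the last two factors flat, and the first of charge less than one.

\smallskip
\noindent{\it $E_7$.} Use $SU(2)\times\Spin(12)$, under which
${\bf56}=({\bf2},{\bf12})\oplus({\bf1},{\bf32})$. If $\epsilon$ generates the
kernel of $\Spin(12)\to SO(12)$, then $(-1,\epsilon)$ generates the centre of
$E_7$. Take a flat $SO(12)$-bundle with $w_2=w$, as above, and an instanton for
$SU(2)$ with twist $w$ and charge less than one. \qed

\end{document}
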